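\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{ThA}{Theorem A}
\newtheorem*{ThB}{Theorem B}
\newtheorem*{CoC}{Corollary C}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}

\title{Rescaled expansiveness and star flows without genericity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Wen and Wen proved that rescaled expansiveness, the local star property and multisingular hyperbolicity are equivalent for isolated chain transitive sets of $C^1$ generic vector fields. We obtain an equivalence that needs neither genericity nor isolation. For every $C^1$ vector field, a nontrivial chain transitive set with hyperbolic singularities is robustly rescaling expansive if and only if it is locally star, if and only if it is multisingular hyperbolic. In particular every star flow, in any dimension, is multisingular hyperbolic and is expansive on its chain recurrent set. This answers a question of Bonatti and da Luz.
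\end{abstract}

\maketitle

\section{Introduction}

When regular orbits of a flow accumulate on a singularity, there are two natural ways to ask that distinct orbits separate. Komuro \cite{K} measures the separation on a fixed scale, and Wen-Wen \cite{WW} measure it against the flow speed. Throughout, $M$ is a closed Riemannian manifold of dimension $d$, and $X$ is a $C^1$ vector field with flow $\varphi_t$ and tangent flow $\Phi_t$.

\begin{Definition}
A compact invariant set $\Lambda$ is {\it rescaling expansive} if to each $\epsilon>0$ corresponds $\delta>0$ with the following property. Whenever $x,y\in\Lambda$ and an increasing continuous $\theta:\R\to\R$ satisfy
$$d(\varphi_t(x),\varphi_{\theta(t)}(y))\le\delta\|X(\varphi_t(x))\|\quad\text{for all }t,$$
one has $\varphi_{\theta(t)}(y)\in\varphi_{[-\epsilon,\epsilon]}(\varphi_t(x))$ for all $t$. For {\it Komuro expansiveness}, $\theta$ is a homeomorphism, the bound is $\delta$, and the conclusion is required for some $t$. Either property holds {\it robustly} if there is a neighborhood $U$ of $\Lambda$ such that, for every $Y$ that is $C^1$ close to $X$, the maximal invariant set of $Y$ in $U$ has the property.
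\end{Definition}

The set $\Lambda$ is {\it locally star} if there are neighborhoods $\cU_0$ of $X$ and $U_0$ of $\Lambda$ such that no $Y\in\cU_0$ has a non-hyperbolic singularity or periodic orbit contained in $U_0$. When $U_0=M$, $X$ is a {\it star} vector field. Chain transitivity always refers to chains inside $\Lambda$, and {\it nontrivial} means that $\Lambda$ is not a single singularity.

The {\it index} of a hyperbolic periodic orbit is the dimension of its stable space for the linear Poincar\'e flow $\psi_t$, which acts on the normal bundle $N=X^\perp$. Let $\sigma$ be a singularity with Lyapunov exponents
$$\lambda_1\le\dots\le\lambda_s<0<\lambda_{s+1}\le\dots\le\lambda_d.$$
If $\lambda_s+\lambda_{s+1}>0$, we call $\sigma$ {\it positive} and put $\ind\sigma=s-1$. If $\lambda_s+\lambda_{s+1}<0$, we call it {\it negative} and put $\ind\sigma=s$. This is the periodic index of \cite{SGW}, and we simply call it the index of $\sigma$. A positive singularity is {\it Lorenz-like in $\Lambda$} if $\lambda_{s-1}<\lambda_s$ and its strong stable manifold $W^{ss}(\sigma)$, of dimension $s-1$, meets $\Lambda$ only at $\sigma$. (There is no condition if $s=1$.) For a negative singularity one reverses time. We write $m(\cdot)$ for the mininorm.

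\begin{Definition}\label{msh}
A compact invariant set $\Lambda$ is {\it multisingular hyperbolic} if there is an integer $j$ such that:
\begin{enumerate}
\item over the regular points of $\Lambda$, $\psi_t$ has a dominated splitting $N=E\oplus F$ with $\dim E=j$;
\item for every small neighborhood $V$ of the singularities of $\Lambda$ there are $\eta,T>0$ such that $\|\psi_t|_{E_x}\|<e^{-\eta t}$ and $m(\psi_t|_{F_x})>e^{\eta t}$ whenever $t\ge T$ and $x,\varphi_t(x)\in\Lambda\setminus V$;
\item every singularity of $\Lambda$ is Lorenz-like in $\Lambda$ and has index $j$.
\end{enumerate}
The bundle $E$ or $F$ may be zero.
\end{Definition}

The notion is due to Bonatti-da Luz \cite{BL}. We use the formulation of Crovisier-da Luz-Yang-Zhang \cite{CLYZ}, as in \cite{PYYZ}; see \cite[Theorems D and E]{CLYZ} for the comparison with the original one.

Wen-Wen \cite{WW} showed that multisingular hyperbolic sets are rescaling expansive. They also showed that, for $X$ in a residual set and $\Lambda$ isolated and chain transitive, both properties are equivalent to the local star property. Pacifico-Yang-Yang-Zheng \cite{PYYZ} recently strengthened the first result to robust Komuro expansiveness. They deduced the corresponding generic equivalence, and the expansiveness of the chain recurrent set for an open and dense set of star flows.

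These restrictions come from \cite{BL}, where multisingular hyperbolicity is proved for an open and dense set of star flows. Whether it holds for all star flows is Question 1 of \cite{BL}, repeated in \cite{CLYZ}. The answer is yes without singularities, by Gan-Wen \cite{GW}. Bohorquez-da Luz-Jaque \cite{BLJ} obtained it in dimension three, for robustly chain transitive classes, and under the hypothesis that all nearby critical elements robustly have the same index. We prove it in general.

\begin{ThA}
Let $X$ be any $C^1$ vector field on $M$. Every nontrivial chain transitive set of $X$ that is locally star is multisingular hyperbolic and robustly rescaling expansive.
\end{ThA}

This leads to a form of the Wen-Wen equivalence that holds for all vector fields.

\begin{ThB}
For every $C^1$ vector field $X$ and every nontrivial chain transitive set $\Lambda$, isolated or not, the following are equivalent:
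\begin{enumerate}
\item $\Lambda$ is robustly rescaling expansive and its singularities are hyperbolic.
\item $\Lambda$ is locally star.
\item $\Lambda$ is multisingular hyperbolic.
\item $\Lambda$ is robustly Komuro expansive.
\end{enumerate}
\end{ThB}

\begin{CoC}
Every nontrivial chain class of a star vector field is multisingular hyperbolic. The chain recurrent set of a star vector field is both rescaling expansive and Komuro expansive.
\end{CoC}

The implication $(3)\Rightarrow(4)$ is \cite[Theorem A]{PYYZ}, and we use that paper for nothing else. Neither qualification in (1) can be dropped. For robustness, suspend a diffeomorphism that is conjugate to a hyperbolic toral automorphism and has a non-hyperbolic fixed point. For the singularities, note that every vector field on the circle is rescaling expansive, including the chain transitive field $(1-\cos x)\partial_x$.

The difficulty in Theorem A is to show that only one index occurs near $\Lambda$. For a non-generic field, a perturbation that creates one connection may destroy the chain relation needed for the next, so one cannot simply build a heterodimensional cycle. Instead we take the largest index $j$ that occurs and {\it shorten} periodic orbits of index $j$ while keeping a prescribed arc. The region where the speed is at least $e^{-D}$ has rescaled volume only $O(D)$, so shadowing reduces the period of an orbit in that region to $O(D^{3/2})$. An orbit this short leaves a gap among the depths of its visits to the singularities. A perturbation made in the gap halves $D$, and we repeat. This bounds the length of arcs that behave as if the index were smaller. A last argument shows that the limits of orbits of index $j$ fill $\Lambda$.

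Rescaling and quasi-hyperbolic strings are ideas of Liao; see \cite{L2,G,GY,HW}. Working with an extremal index, and using gaps between visits to make room for a perturbation, go back to Ma\~n\'e \cite{M1,M2}. Our use of strings when one bundle is already under control is inspired by Bonatti-Gan-Yang \cite{BGY}.

\section{Perturbation lemmas}

Until the end of Section 7, $\Lambda$ is nontrivial, chain transitive and locally star, with neighborhoods $\cU_0,U_0$. Its singularities form a finite set $\Sigma$ of saddles, and we assume that $\overline{U_0}$ contains no others. Conjugating by diffeomorphisms $C^\infty$ close to the identity and supported near $\Sigma$, we consider only perturbations that vanish on $\Sigma$. The letters $C,c$ denote positive constants that may change from line to line. They do not depend on the perturbation, on the orbit, or on the parameters $R,D,\delta$ below. The length of an orbit arc is its duration, and periods need not be minimal.

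We quote four classical results. The first is Liao's estimate \cite{L1}; see also \cite{GW,LGW}. Its proof only perturbs near the periodic orbit.

\begin{Proposition}\label{liao}
After shrinking $\cU_0$ and $U_0$, there are $\eta_0,T_0>0$ with the following property. Let $x(t)$ be a periodic orbit of $Y\in\cU_0$ in $U_0$, with a period $L$ and hyperbolic splitting $N^s\oplus N^u$. Then $\|\psi_t|_{N^s}\|\le e^{-2\eta_0t}m(\psi_t|_{N^u})$ at each of its points for $t\ge T_0$. For every partition $0=t_0<\dots<t_k=L$ with steps at least $T_0$,
$$\prod_i\|\psi_{t_{i+1}-t_i}|_{N^s_{x(t_i)}}\|\le e^{-\eta_0L},\qquad \prod_i m(\psi_{t_{i+1}-t_i}|_{N^u_{x(t_i)}})\ge e^{\eta_0L}.$$
\end{Proposition}

A {\it fundamental sequence of index $i$} consists of fields $X_n\to X$ and periodic orbits $\gamma_n$ of $X_n$, of index $i$, such that every neighborhood of $\Lambda$ contains $\gamma_n$ for large $n$. The ergodic closing lemma for flows \cite{W1} gives:

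\begin{Proposition}\label{ecl}
Every ergodic measure on $\Lambda$ that is not carried by a singularity is the limit of the periodic measures of a fundamental sequence.
\end{Proposition}

Next come the connecting lemma for chains \cite{BC,C} and Hayashi's connecting lemma \cite{H,WX,W2}. See \cite[Section 2.3]{STW} for statements for flows.

\begin{Proposition}\label{chain}
Let $Q\subset U_0$ be compact and invariant, and let $x,y\in Q$ be regular points with $y$ chain attainable from $x$ inside $Q$. For every neighborhood of $Q$, there are fields arbitrarily close to $X$ with an orbit arc of positive length from $x$ to $y$ in that neighborhood.
\end{Proposition}

\begin{Proposition}\label{hayashi}
Let $X_0$ be a $C^1$ field on an open set $O$, and let $z$ be a regular non-periodic point whose forward orbit is relatively compact in $O$. Given $\kappa>0$, there is a compact forward orbit arc from $z$ such that, for each neighborhood $\Delta\subset O$ of this arc, there are a neighborhood $W$ of $z$ and $\kappa'>0$ with the following property.

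Let $Y$ be a field on a manifold containing $O$ that is $\kappa'$-close to $X_0$ in $C^1(O)$. Let $\alpha$ be a $Y$-arc from $p\notin\Delta$ to $W$, and $\beta$ a $Y$-arc from $W$ to $q\notin\Delta$. Then some field equal to $Y$ off $\Delta$, and $\kappa$-close to $X_0$ in $C^1(O)$, has an arc from $p$ to $q$ contained in $\alpha\cup\Delta\cup\beta$.
\end{Proposition}

We have stated both lemmas in the local form that their proofs give. Outside the perturbation boxes the new orbit is made of pieces of the given chain or arcs, and the constants of a box depend only on the field in that box.

Let $\pi:\PP M\to M$ be the projective tangent bundle, with the flow induced by $\Phi_t$. A regular point $x$ of $Y$ {\it lifts} to the line $\R Y(x)$. The extended linear Poincar\'e flow \cite{LGW}, still written $\psi_t$, is induced by $\Phi_t$ on the spaces $T_{\pi(e)}M/e\cong e^\perp$. Its rescaled version is $\psi^*_t=\psi_t/\|\Phi_t|_e\|$.

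By Proposition \ref{liao}, the limit lines of a fundamental sequence of index $i$ form a compact invariant set with a dominated splitting $E^i\oplus F^i$, the limit of $N^s\oplus N^u$. Apply the product estimates to many periods, and average over the initial point. For $T\ge T_0$, every limit $\nu$ of the lifted periodic measures then satisfies
\begin{equation}\label{limit}
\int\log\|\psi_T|_{E^i}\|\,d\nu\le-\eta_0T,\qquad\int\log m(\psi_T|_{F^i})\,d\nu\ge\eta_0T,
\end{equation}
and also $\int\log\|\Phi_T|_e\|\,d\nu=0$.

\section{Passages near singularities}

At $\sigma\in\Sigma$ take a chart in which $\sigma=0$. Put $A=DX(0)$ and $|x|=\max(|x^s|,|x^u|)$, with Euclidean norms on $E^s$ and $E^u$ adapted to $A$. Fix small disjoint balls $B_\sigma=\{|x|<r_0\}\subset U_0$. The {\it depth} of a point is
$$u(x)=\log(r_0/|x|)\ \text{ on }B_\sigma,\qquad u=0\ \text{ outside these balls}.$$
Write $B_\sigma(R)=B_\sigma\cap\{u>R\}$. For $\cU_0$ small and $Y\in\cU_0$, we have $ce^{-u}\le\|Y\|\le Ce^{-u}$ on $U_0$. The depth of an arc is the supremum of $u$ on it.

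A {\it passage} is a maximal regular orbit arc in some $B_\sigma$. It consists of a {\it descent}, in the cone $|x^s|\ge|x^u|$, followed by an {\it ascent}, in the cone $|x^u|\ge|x^s|$. The depth increases on the first and decreases on the second, at a rate between $c$ and $C$. On a local stable or unstable manifold one part is missing and the depth of the passage is infinite. An interval is a {\it gap} for an arc if it does not contain the depth of any passage that meets the arc.

\begin{Lemma}\label{gap}
Given $G\ge1$, there is $c_G>0$ such that for large $R$ every arc of length at most $c_GR^2$ has a gap $[R',R'+G]\subset[3R/4,R]$.
\end{Lemma}

\begin{proof}
A passage of depth at least $3R/4$ has length at least $cR$. So at most $2+c_GR/c$ of them meet the arc. For small $c_G$ this is less than the number of disjoint intervals of length $G$ that fit in $[3R/4,R]$.
\end{proof}

An {\it $(R,G)$-excursion} at $\sigma$ is an orbit arc in $U_0\setminus B_\sigma(R)$ from $y$ to $x$, where $x,y\in\partial B_\sigma(R)$, and where $y$ lies on the ascent and $x$ on the descent of passages of depth at least $R+G$. We will refer to the next construction as {\it closing} the excursion.

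\begin{Lemma}\label{close}
For every $C^1$ ball $\cU\subset\cU_0$ about $X$ there are $G,R_0,\tau_0,\kappa>0$ and a neighborhood $\cV\subset\cU$ of $X$ with the following property. Let $Y\in\cU$ agree on $B_\sigma$ with a field of $\cV$, and have an $(R,G)$-excursion at $\sigma$ from $y$ to $x$, with $R\ge R_0$. Then the convex set of parameters
$$\tau\ge\tau_0,\qquad v^s\in E^s,\ |v^s-x|<\kappa|x|,\qquad v^u\in E^u,\ |v^u-y|<\kappa|y|$$
is nonempty. It parametrizes continuously fields $Y'\in\cU$ such that:
\begin{enumerate}
\item $Y'=Y$ off $B_\sigma(R)$, and $Y'=A$ on a neighborhood of $\sigma$ independent of the parameters;
\item the $Y'$-orbit of $x$ runs in $\overline{B_\sigma(R)}$ to $y$ in time $\tau$, and equals $e^{tA}v^s+e^{(t-\tau)A}v^u$ for $\tau_0/2\le t\le\tau-\tau_0/2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Rescale $B_\sigma(R)$ to the unit ball; this does not change derivatives of vector fields. If $G,R_0$ are large and $\cV$ is small, then $\|Y-A\|_{C^1}$ on this ball, $|x^u|$ and $|y^s|$ are as small as we wish. With a bump function, replace $Y$ by $A$ on the ball of radius $1/2$, without changing it near the unit sphere.

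Fix $t_1$ with $\|e^{t_1A}|_{E^s}\|,\|e^{-t_1A}|_{E^u}\|\le1/4$. On $[t_1,t_1+1]$, the orbit of $x$ and the curve in (2) are orbit arcs of $A$. For $\kappa$ small and $\tau_0$ large, both are as close as we wish to $e^{tA}x^s$. A small push in a flowbox of fixed size about this arc, inside the stable cone, takes the first to the second. A symmetric push in the unstable cone takes the curve to the backward orbit of $y$. The resulting orbit crosses each box only once, because the depth is monotone in each cone. Both pushes are $C^1$ small and depend continuously on the parameters.
\end{proof}

If there is no gap, an orbit that goes deep enough can still be captured by $\sigma$ at a bounded cost in depth.

\begin{Lemma}\label{capture}
For every neighborhood $\cV$ of $X$ there is $G_1$ such that the following holds for $R$ large and $Y$ close to $X$. Let $\alpha$ be a $Y$-arc from $p\notin B_\sigma(R)$ to $B_\sigma(R+G_1)$. Then there is $Y'\in\cV$ with an arc in $(\alpha\cup B_\sigma(R))\setminus B_\sigma(R+G_1)$ from $p$ to a point of $W^s_{loc}(\sigma,Y')$ of depth $R+G_1$. The field $Y'$ differs from $Y$ only in the interior of the stable cone of $B_\sigma(R)$.
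\end{Lemma}

\begin{proof}
Rescale $B_\sigma(R)$ to the ball $O$ of radius $2$. Apply Proposition \ref{hayashi} to $X_0=A$ at each unit vector of $E^s$, with $\overline\Delta$ in the open stable cone. Finitely many of the sets $W$ cover the unit sphere of $E^s$. Choose $G_1$ so large that the corresponding sets $\Delta$ have depth less than $R+G_1$, and that every descent reaching this depth meets one of the sets $W$ when $Y$ is close to $A$ on $O$.

Stop $\alpha$ in such a $W$, on its first descent to depth $R+G_1$. Let $\beta$ be an arc of $W^s_{loc}(\sigma,Y)$ from $W$ to depth $R+G_1$. Proposition \ref{hayashi} gives the result.
\end{proof}

The next proposition is essentially contained in \cite{LGW,SGW}. We include a proof adapted to our setting. For $\sigma$ positive, let $C_\sigma\subset T_\sigma M$ be the invariant subspace with exponents $\lambda_s,\dots,\lambda_d$. For $\sigma$ negative, use $\lambda_1,\dots,\lambda_{s+1}$.

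\begin{Proposition}\label{sing}
Every $\sigma\in\Sigma$ is positive or negative, and is Lorenz-like in $\Lambda$. Moreover:
\begin{enumerate}
\item closing an excursion at $\sigma$ gives a periodic orbit of index $\ind\sigma$;
\item some fundamental sequence of index $\ind\sigma$ accumulates on $\sigma$;
\item if $X_n\to X$, and $x_n\to\sigma$ are regular points whose backward $X_n$-orbits lie in shrinking neighborhoods of $\Lambda$, then every limit of $\R X_n(x_n)$ lies in $\PP C_\sigma$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Since $\Lambda$ is nontrivial and chain transitive, it contains regular points $y\in W^u_{loc}(\sigma)$ and $x\in W^s_{loc}(\sigma)$. Join $y$ to $x$ by Proposition \ref{chain}. Then use Proposition \ref{hayashi}, first at $x$ and then at $y$, to attach this arc to the local invariant manifolds of the perturbed field. We get fields arbitrarily close to $X$ with a homoclinic orbit of $\sigma$ in any given neighborhood of $\Lambda$. If $x$ lies in a strong stable manifold, the homoclinic orbit can be attached to its continuation. A homoclinic orbit contains an $(R,G)$-excursion for all large $R$. So excursions exist, and (2) will follow from (1).

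The orbits obtained by closing a given excursion are hyperbolic and form a connected family. Hence they have the same index $i$. Choose $v^s,v^u$ with nonzero components of exponents $\lambda_s,\lambda_{s+1}$, and let $\tau\to\infty$. The fields equal $A$ near $\sigma$, so the discussion leading to \eqref{limit} applies to the limit lines over $\sigma$. A limit $\nu$ of the lifted measures is carried by these lines.

For an ergodic component of $\nu$, the exponent $\lambda$ of the line is $\lambda_s$ or $\lambda_{s+1}$. Both occur, as $\int\lambda\,d\nu=0$. The exponents $\mu_1\le\dots\le\mu_{d-1}$ of $\psi_t$ are obtained by deleting one copy of $\lambda$ from $\lambda_1,\dots,\lambda_d$. Suppose $i<s$. By \eqref{limit}, $\int\mu_{i+1}\,d\nu>0$. This excludes $i\le s-2$, for then $\mu_{i+1}\le\lambda_s$. So $i=s-1$, and $\mu_s+\lambda=\lambda_s+\lambda_{s+1}$ for every component. Integrating shows that $\sigma$ is positive. Domination on a component with $\lambda=\lambda_{s+1}$ gives $\lambda_{s-1}<\lambda_s$. The case $i\ge s$ is symmetric. This proves (1).

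From now on let $\sigma$ be positive. Suppose $W^{ss}(\sigma)\cap\Lambda\ne\{\sigma\}$. Use a homoclinic orbit in $W^{ss}$, choose $v^s\in E^{ss}$, and let $\tau\to\infty$. The limit lines over $\sigma$ carry a dominated splitting $E\oplus F$ of index $s-1$. They include a line $e=\R(v+v')$ with $0\ne v\in E^{ss}$ and $0\ne v'\in E^u$. Over limit lines in $E^u$ we have $E=E^{ss}$, and over those in $E^{ss}$ we have $F=E^u$. Modulo $e$, the vectors $v$ and $-v'$ define the same nonzero class. Its direction approaches $E$ in the future and $F$ in the past. By domination it lies in both $E_e$ and $F_e$, which is absurd.

Finally, suppose (3) fails. Then, along a subsequence, the backward orbit of $x_n$ enters a narrow cone about $E^{ss}$ in bounded time. It stays in the cone until it leaves a fixed small ball. The exit points accumulate on a regular point of $\Lambda$ whose forward orbit stays in the cone and the ball. That point lies in $W^{ss}(\sigma)$, a contradiction.
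\end{proof}

\section{The maximal index}

Fundamental sequences exist by Proposition \ref{chain}. Let $j$ be their largest index. Let $K\subset\PP M$ consist of the limit lines of all fundamental sequences of index $j$, together with the spaces $\PP C_\sigma$ for $\ind\sigma=j$. Put $\Gamma=\pi(K)\subset\Lambda$. Both sets are compact and invariant. By Proposition \ref{sing}, $\Gamma$ is the set of limit points of fundamental sequences of index $j$, and $K_\sigma=K\cap\pi^{-1}(\sigma)$ lies in $\PP C_\sigma$ for every $\sigma$.

If $\sigma$ is positive of index $j$, then $E^{ss}\oplus(C_\sigma/e)$ is a dominated splitting of index $j$ over $\PP C_\sigma$. The negative case is symmetric. By uniqueness of dominated splittings, $K$ carries a dominated splitting $E\oplus F$ with $\dim E=j$. For a large $T$, define on $K$
$$a(e)=-\frac1T\log\|\psi^*_T|_{E_e}\|,\qquad b(e)=\frac1T\log m(\psi^*_T|_{F_e}).$$
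If $E=0$ or $F=0$, we let the corresponding function be a large constant. Extend $a,b,E,F$ continuously to a compact neighborhood of $K$. Submultiplicativity, averaged over the initial phase, gives a constant $C_0$ such that along orbits in $K$, for $t\ge0$,
\begin{equation}\label{sub}
\log\|\psi_t^*|_E\|\le C_0-\int_0^ta,\qquad\log m(\psi^*_t|_F)\ge\int_0^tb-C_0.
\end{equation}

Let $u_+$ equal $u$ on the balls of the positive singularities and $0$ elsewhere. Let $\chi_+$ be a smooth function supported in those balls and equal to $1$ near their centers. The derivative of $\chi_+\log\|X\|$ along the flow extends continuously to $\PP M$ as
$$\omega_+(\R v)=\chi_+\langle\nabla_vX,v\rangle+(X\chi_+)\log\|X\|,\qquad\|v\|=1.$$
Define $u_-,\chi_-,\omega_-$ in the same way from the negative singularities.

An ergodic measure on $K_\sigma$ is given the index of $\sigma$. Any other ergodic measure on $K$ is called {\it regular}. It is the lift of its projection, and is given the index of a fundamental sequence provided by Proposition \ref{ecl}. All these indices are at most $j$. A measure or singularity of index less than $j$ is called {\it low}.

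\begin{Lemma}\label{measures}
For $T$ large there is $\eta\in(0,\eta_0/2)$ such that $a+b\ge2\eta$ on $K$, $a\ge2\eta$ on $K_\sigma$ for every positive $\sigma$ of index $j$, and every ergodic measure $\nu$ on $K$ satisfies:
\begin{enumerate}
\item $\int(b+2\omega_+)\,d\nu\ge2\eta$;
\item $\int(a-2\omega_-)\,d\nu\ge2\eta$ if $\nu$ has index $j$;
\item $\int(a-2\omega_+)\,d\nu<0$ if $\nu$ is low.
\end{enumerate}
\end{Lemma}

\begin{proof}
The bound on $a+b$ is the domination. Let $\nu$ be regular of index $i\le j$. By recurrence, $\int\omega_\pm\,d\nu=0$. Dominated splittings are nested, so $F\subset F^i$ on the support of $\nu$. Also $E=E^i$ if $i=j$, and $E\cap F^i\ne0$ if $i<j$. Thus (1)--(3) follow from \eqref{limit}.

Let $\nu$ live on $K_\sigma$, with $\ind\sigma=i$. Define $\lambda$ and $\mu_k$ as in the proof of Proposition \ref{sing}. If $\sigma$ is positive, then $\lambda\ge\lambda_s$ because $K_\sigma\subset\PP C_\sigma$. Hence $\mu_i=\lambda_{s-1}$ and $\mu_{i+1}+\lambda\ge\lambda_s+\lambda_{s+1}$. Together with the symmetric case, this gives
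$$\mu_i-\lambda<0<\mu_{i+1}+\lambda\quad(\sigma\text{ positive}),\qquad\mu_i+\lambda<0<\mu_{i+1}-\lambda\quad(\sigma\text{ negative}).$$
The top exponent of $\psi^*|_E$ is $\mu_j-\lambda$, and the bottom exponent of $\psi^*|_F$ is $\mu_{j+1}-\lambda$. The mean of $\omega_+$ is $\lambda$ for positive $\sigma$ and $0$ for negative $\sigma$, and the reverse holds for $\omega_-$. If $i<j$, then $\int a\,d\nu\le\lambda-\mu_j\le\lambda-\mu_{i+1}$, which is (3).

A continuous linear cocycle over a compact set is uniformly contracting if all its exponents are negative for every ergodic measure, and similarly for expansion. So, over $K_\sigma$, the cocycle $\|\Phi_t|_e\|^2\psi^*_t|_F$ is uniformly expanding for positive $\sigma$, and $\psi^*_t|_F$ is for negative $\sigma$. If $i=j$, the cocycle $\psi^*_t|_E$ is uniformly contracting for positive $\sigma$, and $\|\Phi_t|_e\|^2\psi^*_t|_E$ is for negative $\sigma$. The remaining assertions follow for large $T$.
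\end{proof}

Fix $T$ and $\eta$, and put $\zeta=\eta/8$. We choose a small neighborhood $\cW$ of $K$, and then a small $C^1$ ball $\cU$ about $X$ and a small neighborhood $U$ of $\Lambda$. We require $\cU$ to lie in the neighborhood that Lemma \ref{close} associates with some fixed ball in $\cU_0$, and denote the corresponding $G$ by $G_0$.

A regular arc $x(t)$ of $Y\in\cU$ is {\it admissible} if its lift lies in $\cW$. Integrals of $a$ and $b$ are taken along the lift, and we write $u(t)$ for $u(x(t))$. A {\it $j$-orbit} is a periodic orbit of index $j$ of a field in $\cU$ that is contained in $U$.

\begin{Lemma}\label{arcs}
If the neighborhoods are small enough, there is an open neighborhood $V$ of the positive singularities of index $j$ such that:
\begin{enumerate}
\item on admissible arcs $a+b\ge\eta$, and $a\ge\eta$ at the points of $V$;
\item on admissible arcs $\int_p^qb\ge\eta(q-p)-2u_+(p)-C$;
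\item on admissible arcs staying close enough to a low singularity, $\int_p^qa\le2|u(q)-u(p)|+C$;
\item every $j$-orbit is admissible, the mean of $a$ on it is at least $\eta$, and
$$\log\|\psi^*_{q-p}|_{N^s_{x(p)}}\|\le-\int_p^qa+\frac\zeta2(q-p)+C.$$
\end{enumerate}
\end{Lemma}

\begin{proof}
Item (1) follows by continuity. Suppose that a continuous function has mean greater than $h$ for every invariant measure of a compact invariant set. Then its average over some fixed time exceeds $h$ everywhere on the set, and this persists for nearby points and flows. So its integral over any nearby arc of length $\ell$ is at least $h\ell-C$. Apply this to $b+2\omega_+$ on $K$, and to $2\omega_+-a$ on $K_\sigma$ for low $\sigma$. Along $Y$-orbits, $\omega_+$ is uniformly close to the derivative of $\chi_+\log\|Y\|=-u_++O(1)$. This gives (2) and (3).

By the definition of $K$, as $\cU$ and $U$ shrink, the lifts of $j$-orbits approach $K$ and their stable bundles approach $E$. So we may assume that $-T^{-1}\log\|\psi_T^*|_{N^s}\|$ is within $\zeta/2$ of $a$. Then (4) follows from Proposition \ref{liao} and the argument for \eqref{sub}.
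\end{proof}

\section{Strings and hyperbolic times}

Fix a large $S\ge1$ with $\zeta S\ge C_0+10$. A {\it string} is an admissible arc $x([p,q])$ with $q-p\ge S$ such that
\begin{equation}\label{string}
\int_p^ta\ge\zeta(t-p),\qquad\int_t^qb\ge\zeta(q-t)\qquad(p\le t\le q).
\end{equation}
A {\it $\delta$-chain of strings} is a bi-infinite sequence of strings of one field $Y$ in which the initial point $x'$ of each string is within $\delta\|Y(x')\|$ of the end of the previous one. We allow two variants. The sequence may begin with an admissible half orbit $x((-\infty,q])$ satisfying only the second inequality. It may end with an admissible arc of length at least $S$ satisfying only the first. We parametrize the chain by $x(t)$.

The next lemma is a version of Liao's shadowing lemma \cite{L2,G,HW}. We prove it because we need it to be uniform in $Y$.

\begin{Lemma}\label{shadow}
If $\cW$ and $\cU$ are small enough, then for small $\delta$ every $\delta$-chain of strings is shadowed by a $Y$-orbit $y(t)$, in the sense that
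$$d(y(\theta(t)),x(t))\le C\delta\|Y(x(t))\|,\qquad|\theta'-1|\le C\delta,$$
with $\theta$ piecewise affine. Moreover:
\begin{enumerate}
\item a periodic chain gives a hyperbolic periodic orbit of index $j$, which closes up after one period of the chain;
\item a chain that is eventually periodic in the future (past) gives an orbit in the stable (unstable) manifold of the corresponding periodic orbit;
\item if the chain begins with a half orbit on which $\int_t^q(b-\zeta)\to\infty$ as $t\to-\infty$, then the distance above tends to $0$ as $t\to-\infty$.
\end{enumerate}
\end{Lemma}

\begin{proof}
On a string put
$$w(t)=\max\Big\{-\int_p^t(a-\zeta),\ -\int_t^q(b-\zeta)\Big\}.$$
On an initial half orbit use only the second term, and on a final arc only the first. Then $w\le0$, $w$ vanishes at the junctions, and
\begin{equation}\label{weight}
\zeta-a\le w'\le b-\zeta\quad\text{almost everywhere}.
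\end{equation}
Divide each member of the chain into steps $[t_k,t_{k+1}]$ of length between $S$ and $2S$. Let $P_k$ be the sectional Poincar\'e map between the normal spaces at $x(t_k)$ and $x(t_{k+1})$, each measured in units of the flow speed at its base point. As in \cite[Section 3]{WW}, these maps are defined on balls of a uniform radius $r$.

If $r,\delta,\cW,\cU$ are small, then $DP_k$ is uniformly as close as we wish to $\psi^*_{t_{k+1}-t_k}$ at a nearby point of $K$. Indeed, the tangent flows of $Y$ and $X$ are close for bounded times, and $Y$ has relative variation $O(r)$ on a ball of relative radius $r$. Hence we can write $P_k=\Psi_k+\phi_k$, where $\Psi_k$ is linear and respects $E\oplus F$, it satisfies \eqref{sub} for this step with $C_0+1$ in place of $C_0$, and ${\rm Lip}\,\phi_k$ is as small as we wish. Also $\phi_k(0)=0$, except when $t_{k+1}$ is a junction, where $\|\phi_k(0)\|\le C\delta$.

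Give the $k$th space the norm $e^{-w(t_k)}\max(\|v^E\|,\|v^F\|)$. By \eqref{weight} and the choice of $S$, both $\Psi_k|_E$ and $(\Psi_k|_F)^{-1}$ now have norm at most $1/4$. The Lipschitz constants of the $\phi_k$ change by a bounded factor, so we may assume that they are at most $1/4$. Write the equations $v_{k+1}=P_k(v_k)$ as
\begin{equation}\label{fixed}
v^E_{k+1}=\Psi_kv_k^E+\phi_k^E(v_k),\qquad v_k^F=\Psi_k^{-1}\big(v_{k+1}^F-\phi_k^F(v_k)\big),
\end{equation}
with $v^F=0$ at the last point if there is one. In the weighted supremum norm, the right sides contract distances by $1/2$ between bounded sequences with $\|v_k\|\le r$. Since $w\le0$, and $w=0$ at the junctions, there is a unique such solution, and $\|v_k\|\le C\delta e^{w(t_k)}$. The transit times between the sections are $t_{k+1}-t_k+O(\delta)$. This gives $y$, $\theta$ and (3).

For a periodic chain, take periodic subdivisions. The solution is periodic by uniqueness. The derivatives $DP_k$ along it are hyperbolic in the weighted norms, with stable dimension $j$. This is (1). The same contraction estimate shows that two bounded solutions on a common infinite tail approach each other exponentially along that tail, which gives (2).
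\end{proof}

Let $x(t)$, $t\in J$, be admissible, where $J=\R$ or $(-\infty,0]$, and let $h\in\{\zeta,2\zeta\}$. Following Pliss \cite{P}, call $r$ a {\it forward $h$-time} if $\int_r^ta\ge h(t-r)$ for all $t\ge r$ in $J$. Call it a {\it backward $h$-time} if $\int_t^rb\ge h(r-t)$ for all $t\le r$. If it is both, it is a {\it hyperbolic $h$-time}. Two hyperbolic times at distance at least $S$ bound a string.

Let $f$ and $g$ be primitives of $a-2\zeta$ and $b-2\zeta$ along the orbit. By Lemma \ref{arcs}(1), $f+g$ is increasing. An admissible periodic orbit on which $a$ has mean at least $\eta$ has a hyperbolic $2\zeta$-time. To see this, take a forward $2\zeta$-time $r$. The mean of $b$ is at least $\eta$, so $g$ attains its maximum on $(-\infty,r]$ at some $s$. Then $s$ is a backward time. It is also a forward time, since $f\ge f(s)$ on $[s,r]$.

We need many hyperbolic times. Let $u_{\rm low}$ equal $u$ on the balls of the low singularities and $0$ elsewhere. We write $|\cdot|$ for the Lebesgue measure of a set of times.

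\begin{Lemma}\label{density}
Let $t_0<t_1$, where $t_0$ is a backward $2\zeta$-time, $t_1$ is a forward $2\zeta$-time, and $\int_{t_0}^{t_1}a\ge4\zeta(t_1-t_0)$. Let $\cH$ be the set of hyperbolic $2\zeta$-times in $[t_0,t_1]$. Then
$$t_1-t_0\le C(1+u(t_0))+C\Big|\bigcup_{p\in\cH}\big[p,\ p+C(1+u_{\rm low}(p))\big]\Big|.$$
\end{Lemma}

\begin{proof}
All times refer to the rate $2\zeta$. The Lipschitz function $t\mapsto\min_{[t,t_1]}f$ is locally constant off the forward times, and it increases by at least $2\zeta(t_1-t_0)$ on $[t_0,t_1]$. So the forward times in this interval have measure at least $c(t_1-t_0)$. We bound their measure from above.

For such a time $r$, let $p=p(r)$ be the last backward time in $[t_0,r]$ with $x(p)\notin V$. If there is none, put $p=t_0$.

\medskip
\noindent{\bf Claim.} {\it Every backward time $s\in[p,r]$ is hyperbolic.}
\medskip

Otherwise $\min_{[s,r]}f<f(s)$, because $r$ is a forward time. Let $s'\in(s,r]$ be the first point where this minimum is attained. On $[s,s')$ we have $f>f(s')$, hence $g<g(s')$. So $s'$ is a backward time. Also $a\le2\zeta$ at $s'$, so $x(s')\notin V$ by Lemma \ref{arcs}(1). This contradicts the choice of $p$ and proves the Claim.

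The running maximum of $g$ is Lipschitz and locally constant off the backward times. The Claim and Lemma \ref{arcs}(2) therefore give
$$C|\cH\cap[p,r]|\ge g(r)-g(p)\ge6\zeta(r-p)-2u_+(p)-C.$$
Thus $r-p\le C|\cH\cap[p,r]|$ or $r-p\le C(1+u_+(p))$. Intervals $[p(r),r]$ with different left endpoints are disjoint, so the times $r$ of the first kind have measure at most $C|\cH|$. For the second kind, note that $p\in\cH$, and that $u_+(p)\le u_{\rm low}(p)+C$ unless $p=t_0$. The lemma follows.
\end{proof}

The next lemma controls the contribution of the low singularities.

\begin{Lemma}\label{low}
Let $\sigma$ be low and $R$ large. Let $x([p,q])$ be an arc of a $j$-orbit with both ends in $\overline{B_\sigma(R)}$ and with the gap $[R,R+G_0]$. Then
$$\int_p^qa\le\zeta(q-p)+2u(p)+2u(q)+C.$$
In particular, a $j$-orbit with this gap does not meet $\overline{B_\sigma(R)}$.
\end{Lemma}

\begin{proof}
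The arc consists of pieces in $\overline{B_\sigma(R)}$ separated by $(R,G_0)$-excursions. Take one excursion; its length $\ell$ is at least $cR$. Close it inside $\cU_0$ with $\tau=\tau_0$. By Proposition \ref{sing}(1), the new orbit has index less than $j$. So its unstable space at the initial point of the excursion contains a unit vector $v$ of the stable space $N^s$ of the original orbit.

By Proposition \ref{liao}, the new return map does not contract $v$. The added passage has bounded length, and the speeds at the two ends of the excursion are comparable. Hence $\|\psi^*_\ell(v)\|\ge c$. By Lemma \ref{arcs}(4), the integral of $a$ over the excursion is at most $\zeta\ell/2+C$.

By Lemma \ref{arcs}(3), each intermediate piece in $\overline{B_\sigma(R)}$ contributes at most $C$, and the end pieces contribute at most $2u(p)+2u(q)+C$. For large $R$, the constants attached to each excursion are at most $\zeta\ell/2$. This proves the inequality. Applied to many periods, it gives the last assertion, because the mean of $a$ is at least $\eta>\zeta$.
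\end{proof}

\begin{Proposition}\label{period}
Consider a $j$-orbit with a period $L$ and depth at most $D$. If its hyperbolic $2\zeta$-times modulo $L$ are covered by $n$ intervals of length $1$, then $L\le C(n+D)$.
\end{Proposition}

\begin{proof}
Apply Lemma \ref{density} with $t_0$ hyperbolic and $t_1=t_0+L$. Note that $n\ge1$. Let $R_1$ be large. The times $p\in\cH$ with $u_{\rm low}(p)\le R_1$ contribute at most $CR_1n$ to the measure of the union.

Fix a low $\sigma$ and $R=2^kR_1\le D$, with $k\ge0$. Consider the times of $\cH$ at which the orbit lies in $B_\sigma$ at a depth in $[R,2R]$. If two of them satisfy $0<q-p\le c_{G_0}R^2$, then Lemmas \ref{gap} and \ref{low} give
$$2\zeta(q-p)\le\int_p^qa\le\zeta(q-p)+8R+C.$$
So $q-p\le CR$. Each window of length $c_{G_0}R^2$ therefore contributes at most $CR$ to the union, and all windows together contribute at most $C(R+L/R)$. Summing over $k$ and $\sigma$, we get
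$$L\le C(R_1n+D)+CL/R_1,$$
with $C$ independent of $R_1$. Now fix $R_1\ge2C$.
\end{proof}

\section{Shortening periodic orbits}

On a shell $k\le u\le k+1$ about a singularity, both the diameter and the flow speed are comparable with $e^{-k}$. Hence, for $D\ge1$ and $\delta\le1$, the set $U\cap\{u\le D\}$ can be partitioned into at most
\begin{equation}\label{cells}
C\delta^{-d}D
\end{equation}
{\it $\delta$-cells}, so that $d(x,y)\le\delta\|Y(x)\|$ for $x,y$ in the same cell and $Y\in\cU$.

A {\it $\rho$-copy} of an arc $x(t)$ is an orbit arc $y(\theta(t))$ with $|\log\theta'|\le\rho$, whose lift and depth are within $\rho$ of those of $x(t)$ at corresponding times. The errors add when copies are composed.

\begin{Lemma}\label{cut}
There is $C_1$ such that the following holds for small $\delta$. Let $\gamma$ be a $j$-orbit of $Y$ of depth at most $D$, where $D\ge1$, whose $C_1\delta$-neighborhood lies in $U$. Let $I$ be an arc or a point of $\gamma$ with no hyperbolic $\zeta$-time in its interior. Then $Y$ has a $j$-orbit $\gamma'$ in that neighborhood, with a period at most $C\delta^{-d}D$, which contains a $C_1\delta$-copy of $I$ within one such period.
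\end{Lemma}

\begin{proof}
Take a period $L\ge S$ of $\gamma$, and a maximal $S$-separated set of hyperbolic $\zeta$-times in $\R/L\mathbb Z$. It divides $\gamma$ into strings, one of which contains $I$. Regard the $\delta$-cells as vertices and the strings as directed edges. The strings form a closed walk, so the one containing $I$ belongs to a simple cycle. By \eqref{cells}, this cycle has $n\le C\delta^{-d}D$ edges. Lemma \ref{shadow} shadows it by a $j$-orbit $\gamma'$ containing a $C_1\delta$-copy of $I$.

Let $\theta(t)$ be a hyperbolic $2\zeta$-time of $\gamma'$, with $t$ in a string $[p,q]$ of $\gamma$. For small $\delta$, the uniform continuity of $a$ and $b$ gives
$$\int_t^ra\ge\zeta(r-t)\quad(t\le r\le q),\qquad\int_r^tb\ge\zeta(t-r)\quad(p\le r\le t)$$
along $\gamma$. Since $p$ and $q$ are hyperbolic $\zeta$-times of $\gamma$, so is $t$. By maximality, $t$ is within $S$ of $p$ or $q$. Thus the hyperbolic $2\zeta$-times of $\gamma'$ are covered by $Cn$ unit intervals. Proposition \ref{period} now bounds the period.
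\end{proof}

The following proposition is the key to Theorem A.

\begin{Proposition}\label{key}
There are neighborhoods $\cV$ of $X$ and $U'$ of $\Lambda$ such that every periodic orbit $\gamma\subset U'$ of index $j$ of a field $Y\in\cV$ has the following properties:
\begin{enumerate}
\item $u_{\rm low}\le C$ on $\gamma$;
\item if an arc $x([p,q])$ of $\gamma$ has depth at most $R$, and $\int_t^qa\le0$ for all $t\in[p,q]$, then $q-p\le C(R+1)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Take $\cV$, $G\ge G_0$ and $\tau_0$ from Lemma \ref{close} for the ball $\cU$. For (2), let $I$ be the given arc. For (1), let $I$ be a point of $\gamma$ with $u_{\rm low}>2$, and put $R=0$. Choose $U'$ and a small $\rho\in(0,1)$ so that the $2\rho$-neighborhood of $U'$ lies in $U$, and so that no $\rho$-copy of an arc as in (2) has a forward $\zeta$-time in its interior. Put
$$D_0=\max\{D_*,8(R+1)\},\qquad D_k=2^kD_0,\qquad\delta_k=D_k^{-1/(2d)},\qquad\rho_k=C_1\sum_{i>k}\delta_i.$$
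Here $D_*$ is a large constant, independent of $Y,\gamma,I$. In particular $\rho_0\le\rho$.

By descending induction we construct $Y_k\in\cU$ and a $j$-orbit $\gamma_k$ of $Y_k$ such that:
\begin{enumerate}
\item[(a)] $Y_k=Y$ on $\{u\le D_k/2\}$;
\item[(b)] $\gamma_k$ has depth at most $D_k$ and lies in the $\rho_k$-neighborhood of $U'$;
\item[(c)] $\gamma_k$ contains a $\rho_k$-copy of $I$.
\end{enumerate}
For large $k$, take $(Y,\gamma)$ itself.

Suppose $(Y_k,\gamma_k)$ is given, with $k\ge1$. Lemma \ref{cut}, with $\delta=\delta_k$, yields a $j$-orbit $\gamma'$ of $Y_k$ with a period at most $CD_k^{3/2}$. It lies in the $\rho_{k-1}$-neighborhood of $U'$ and contains a $\rho_{k-1}$-copy $I'$ of $I$. Since $D_*$ is large, Lemma \ref{gap} provides a gap
$$[R',R'+G]\subset[D_k/4,D_k/3]$$
for $\gamma'$.

Suppose that $\gamma'$ meets $B_\sigma(R')$. By Lemma \ref{low}, $\sigma$ is not low, so $\ind\sigma=j$. The set $I'$ misses $\overline{B_\sigma(R')}$: in case (2) its depth is at most $R+1<R'$, and in case (1) it lies in the ball of a low singularity. Hence $I'$ lies in one $(R',G)$-excursion at $\sigma$.

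Replace $Y_k$ by $Y$ in $B_\sigma(R')$. By (a), this changes nothing down to depth $R'+G$, so the arc is still an $(R',G)$-excursion. Close it with $\tau=\tau_0$. The new field lies in $\cU$. The new orbit contains $I'$ and has index $j$, by Proposition \ref{sing}(1). Its added passage lies in $U'$ and has depth at most $R'+C\tau_0\le D_{k-1}$. Its passages at the other singularities are among those of $\gamma'$, so we may treat these singularities in turn, using the same gap.

The final field equals $Y$ on $\{u\le D_k/4\}$, and (a)--(c) hold for $k-1$. Note that the perturbations do not accumulate: the old one at $\sigma$ is removed before the new one is made.

In case (1), properties (b) and (c) for $k=0$ give $u(I)\le D_0+1$. In case (2), apply Lemma \ref{cut} once more, to $\gamma_0$, with a fixed small $\delta\le\rho/C_1$. We obtain a $2\rho$-copy of $I$ of length at most $CD_0$. Hence $q-p\le C(R+1)$.
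\end{proof}

\begin{Corollary}\label{homog}
There is no low ergodic measure on $K$, and no low singularity in $\Gamma$. After shrinking $\cW$ and $\cU$, every admissible arc satisfies
\begin{equation}\label{aest}
\int_p^qa\ge\eta(q-p)-2u_-(q)-C.
\end{equation}
\end{Corollary}

\begin{proof}
Proposition \ref{key}(1) excludes low singularities from $\Gamma$. Suppose $\nu$ is a low regular measure on $K$. By Lemma \ref{measures}(3), $\int a\,d\nu=-2h$ with $h>0$. Take a $\nu$-typical orbit $x(t)$. Since $\int\omega_\pm\,d\nu=0$, Birkhoff's theorem gives $u(t)=o(|t|)$.

The function $t\mapsto\int_t^0(a+h)$ attains its maximum on $(-\infty,0]$ at some $q$. Then $\int_t^qa\le-h(q-t)$ for all $t\le q$. For each $\ell$, the arc $x([q-\ell,q])$ is a limit of arcs of a fundamental sequence of index $j$. These arcs eventually satisfy the hypothesis of Proposition \ref{key}(2), with $R=o(\ell)$ as $\ell\to\infty$. Thus $\ell\le C(o(\ell)+1)$, which is absurd.

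So Lemma \ref{measures}(2) holds for every invariant measure on $K$, and \eqref{aest} follows as in Lemma \ref{arcs}.
\end{proof}

\section{Proof of Theorem A}

All singularities of $\Gamma$ have index $j$. By Proposition \ref{sing}(3) and the definition of $K$, we can shrink $\cU$ and find a compact neighborhood $U_1$ of $\Gamma$, without singularities outside $\Gamma$, such that
\begin{equation}\label{adm}
\text{every regular backward half orbit of $Y\in\cU$ in $U_1$ is admissible.}
\end{equation}

\begin{Proposition}\label{all}
$\Gamma=\Lambda$.
\end{Proposition}

\begin{proof}
Suppose not. Take a compact neighborhood $U_2\subset{\rm int}\,U_1$ of $\Gamma$. There is $z\in\Lambda\setminus\Gamma$ whose backward orbit lies in $U_2$. Indeed, otherwise $\bigcap_{t\ge0}\varphi_t(U_2\cap\Lambda)=\Gamma$, so that $\Gamma$ would be a proper attractor of the chain transitive set $\Lambda$; see \cite{Co}. The point $z$ is regular, and $x(t)=\varphi_t(z)$, $t\le0$, is admissible. We show that $z\in\Gamma$ in each of three cases.

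\medskip
\noindent{\bf Case 1.} {\it $z\in\alpha(z)$.}

Apply Proposition \ref{chain} to the chain transitive set $\alpha(z)$. We get a fundamental sequence of orbits through $z$ that lie in $U_1$. They are admissible by \eqref{adm}, and $a$ has mean at least $\eta$ on them by \eqref{aest}. So each has a hyperbolic time and is a periodic $0$-chain of strings. By Lemma \ref{shadow}, each has index $j$. Thus $z\in\Gamma$.

\medskip
For the other two cases, fix arbitrarily small neighborhoods: a ball $\cU'$ about $X$, and an open set $U''\supset\Lambda$.

\medskip
\noindent{\bf Case 2.} {\it $\limsup_{t\to\infty}u(-t)/t>0$.}

Take $G$ and $\cV'$ from Lemma \ref{close} for $\cU'$, and $G_1$ from Lemma \ref{capture} for $\cV'$. Put $G'=G+G_1+1$. There are $\sigma\in\Gamma$, $h>0$ and arbitrarily large $t$ with $x(-t)\in B_\sigma(ht)$. By Lemma \ref{gap}, the arc $x([-t,0])$ has a gap $[R,R+G']\subset[3ht/4,ht]$.

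Take the last time before $0$ at which the orbit lies on $\partial B_\sigma(R+G')$. From there it ascends to a point $p$ of depth $R$. It then goes on to $z$ without returning to $\overline{B_\sigma(R)}$. For every $Y$ close enough to $X$, the backward $Y$-orbit of $z$ has the same description, with $G'-1$ in place of $G'$.

By Proposition \ref{chain}, we can choose such a $Y$ for which the forward orbit of $z$ reaches $B_\sigma(R+G_1)$ inside $U''$. Apply Lemma \ref{capture} to the resulting arc from $p$. The perturbation touches neither the ascent to $p$ nor the arc from $p$ to $z$. So we obtain a field in $\cV'$ with an $(R+G_1,G)$-excursion through $z$, contained in $U''$. Closing it gives a periodic orbit through $z$, in $U''$, of a field in $\cU'$. Its index is $\ind\sigma=j$. Thus $z\in\Gamma$.

\medskip
\noindent{\bf Case 3.} {\it $z\notin\alpha(z)$ and $u(-t)=o(t)$.}

By Lemma \ref{arcs}(2) and \eqref{aest}, both $\int_{-t}^0a$ and $\int_{-t}^0b$ are at least $\eta t-o(t)$. So there are arbitrarily negative backward $2\zeta$-times $t_0$, and Lemma \ref{density} applies to $[t_0,0]$. The function $u_{\rm low}$ is bounded on $U_1$. Hence, for large $|t_0|$, this interval contains at least $c|t_0|$ hyperbolic times that are $S$-separated. By \eqref{cells}, for fixed $\delta$ the corresponding points lie in $o(|t_0|)$ cells. Therefore there are hyperbolic times $p<q\le-S$, with $q-p\ge S$, such that $x(p)$ and $x(q)$ lie in the same $\delta$-cell.

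Put $I=x([p,q])$. Apply Lemma \ref{shadow} to the three chains
$$(\dots,I,I,\dots),\qquad\big(x((-\infty,q]),I,I,\dots\big),\qquad\big(\dots,I,I,x([p,0])\big).$$
The first gives a periodic orbit $\gamma$ of $X$ of index $j$. The second gives an orbit $o_1\subset W^s(\gamma)$ with $\alpha(o_1)=\alpha(z)$. The third gives a half orbit $o_2\subset W^u(\gamma)$ ending within $C\delta$ of $z$.

The forward orbit of $z$ misses the compact set $Q=\overline{x((-\infty,-1])}$. Take $\Delta\subset U''$ and $W$ from Proposition \ref{hayashi} at $z$, for perturbations in $\cU'$, with $\overline\Delta\cap Q=\emptyset$. Now choose $\delta$ small. Then $\gamma,o_1,o_2$ lie in $U''$, and $o_2$ ends in $W$. Moreover $\overline\Delta$ misses $\gamma$, and it misses the part of $o_2$ up to a point $p'$ close to $x(-1)$.

Inside $\Lambda\cup o_1\cup\gamma$, some point $y\in W^s_{loc}(\gamma)\setminus\gamma$ is chain attainable from $z$. If $o_1\ne\gamma$, take $y\in o_1$. If $o_1=\gamma$, then $\gamma$ is a proper subset of the chain transitive set $\Lambda$, and we can take $y\in\Lambda$. Use Proposition \ref{chain}, and then Proposition \ref{hayashi} at $y$. We get $Y$ arbitrarily close to $X$ such that the forward orbit of $z$ stays in $U''$ and converges to the continuation $\gamma_Y$.

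If $Y$ is close enough to $X$, an orbit of $W^u(\gamma_Y)$ still follows $o_2$ into $W$. Proposition \ref{hayashi} at $z$ now gives a field in $\cU'$ with a homoclinic orbit of $\gamma_Y$ that lies in $U''$ and passes close to $p'$. An arbitrarily small further perturbation makes it transverse. The Birkhoff-Smale theorem then gives periodic orbits of index $j$ in $U''$ that pass close to $p'$. Since $\cU'$, $U''$ and $\delta$ are arbitrarily small, $x(-1)\in\Gamma$. Thus $z\in\Gamma$.
\end{proof}

\noindent{\bf Proof of Theorem A.}
By Proposition \ref{all}, the splitting $E\oplus F$ is defined and dominated over all regular points of $\Lambda$. By Proposition \ref{sing} and Corollary \ref{homog}, every singularity of $\Lambda$ is Lorenz-like in $\Lambda$ and has index $j$. If $x$ and $\varphi_t(x)$ lie outside a given neighborhood of $\Sigma$, then their depths are bounded and their speeds are comparable. So \eqref{sub}, \eqref{aest} and Lemma \ref{arcs}(2) give item (2) of Definition \ref{msh}. Hence $\Lambda$ is multisingular hyperbolic.

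For the expansiveness we follow \cite[Section 4]{WW}. The set $U_1$ is now a neighborhood of $\Lambda$. Let $x(t)$ be a full orbit of $Y\in\cU$ in $U_1$. We may assume that it is regular, and then it is admissible by \eqref{adm}. Put
$$w(t)=\int_0^t(b-\zeta)\quad(t\ge0),\qquad w(t)=\int_t^0(a-\zeta)\quad(t\le0).$$
This function satisfies \eqref{weight}. It is bounded below, by Lemma \ref{arcs}(2) and \eqref{aest}.

Suppose that an orbit $y(t)$ satisfies $d(x(t),y(\theta(t)))\le\delta\|Y(x(t))\|$ for all $t$, with $\delta$ small. By \cite[Proposition 3.2]{WW}, it crosses the normal section at $x(kS)$ within time $3\delta$ of $\theta(kS)$, and in rescaled coordinates the crossings satisfy $\|v_k\|\le3\delta$ and $v_{k+1}=P_k(v_k)$. Since $w$ is bounded below, $(v_k)$ is bounded in the weighted norm. Both $(v_k)$ and $0$ solve \eqref{fixed}, so the contraction estimate gives $v_k=0$. Thus $y(\theta(0))\in x([-3\delta,3\delta])$. The origin of time is arbitrary, and the smallness required of $\delta$ does not depend on the orbit. So the maximal invariant set of $Y$ in $U_1$ is rescaling expansive. \qed

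\section{Proof of Theorem B}

Theorem A gives $(2)\Rightarrow(1)$ and $(2)\Rightarrow(3)$. By \cite[Theorem B]{CLYZ}, multisingular hyperbolicity passes to the maximal invariant sets of nearby fields in a neighborhood of $\Lambda$. The singularities and periodic orbits of such sets are hyperbolic, so $(3)\Rightarrow(2)$. By \cite[Theorem A]{PYYZ}, $(3)\Rightarrow(4)$.

It remains to deduce (2) from either (1) or (4). Under (4) the singularities of $\Lambda$ are hyperbolic. Indeed, making $X$ linear near a non-hyperbolic singularity produces a segment of singularities or a disc filled with periodic orbits, and either one contradicts Komuro expansiveness. So, under (1) or (4), all singularities near $\Lambda$ of fields near $X$ are hyperbolic.

If (2) fails, then fields arbitrarily close to $X$ have non-hyperbolic periodic orbits in arbitrarily small neighborhoods of $\Lambda$. As in the proof of \cite[Lemma 5.1]{WW}, a further small perturbation makes a power of the return map equal to the identity on an arc. This gives distinct periodic orbits that shadow each other arbitrarily closely, at speeds bounded away from zero. That contradicts both (1) and (4), and Theorem B is proved. \qed

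\medskip
\noindent{\bf Proof of Corollary C.}
Chain classes are chain transitive, so the first assertion follows from Theorem A. Every class has a neighborhood whose maximal invariant set is expansive in both senses. For a nontrivial class this is Theorem B, and a trivial class is a hyperbolic singularity. The classes are the connected components of the compact chain recurrent set. That set is therefore a finite disjoint union of compact invariant sets, each contained in one of these neighborhoods. These pieces are at positive distance from one another, so their union is expansive in both senses. \qed

\end{document}
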